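\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aff}{\operatorname{Aff}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Real forms of simple nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $C^*$-algebra with a real form is isomorphic to its opposite. We settle the converse for unital, simple, separable, nuclear $C^*$-algebras. It is true for the classifiable ones, all of which have real forms, and false in general: the least order of an antiautomorphism of a simple AH algebra can be any of $4,8,16,\ldots,\infty$.
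\end{abstract}

\maketitle

\section{Introduction}

Five years after Connes \cite{Connes} found a factor with no antiautomorphism, Jones \cite{Jones} found one which has antiautomorphisms, but none of order two. Here an \emph{antiautomorphism} is a linear $*$-preserving bijection which reverses products, the basic example being the transpose on $M_n(\C)$. If $\beta$ is an antiautomorphism of a $C^*$-algebra $A$ and $\beta^2=\id$, then $\{a:\beta(a)=a^*\}$ is a \emph{real form} of $A$, that is, a real $C^*$-algebra with complexification $A$. Every real form arises in this way, so that
\begin{equation}\label{eq-Implication}
\text{$A$ has a real form}\quad\Rightarrow\quad A\cong A^{\op}.
\end{equation}
Jones' factor shows that \eqref{eq-Implication} cannot always be reversed. The purpose of this article is to decide whether it can be reversed for simple, separable, nuclear $C^*$-algebras.

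Phillips \cite{Phillips} and Phillips and Viola \cite{PV} carried the asymmetry of Connes' factors over to simple separable $C^*$-algebras, detecting it in a weak closure. This route is closed in the nuclear case, since injective factors with separable predual have real forms (see \cite{Giordano}). Asymmetries of simple nuclear algebras have been found in the nonseparable setting under Jensen's diamond \cite{FH}, for group actions \cite{DHP}, and in the form of automorphisms of the Elliott invariant which do not lift \cite{HP}. These results do not address the converse of \eqref{eq-Implication}.

The question arises even for \emph{classifiable} algebras, by which we mean the unital, simple, separable, nuclear $C^*$-algebras which absorb the Jiang--Su algebra $\JS$ and satisfy the universal coefficient theorem (UCT). The classification theorem makes each of them isomorphic to its opposite, but it gives no control over the order of the resulting antiautomorphism. Boersema \cite{Boersema} produced real forms in the purely infinite case. In the stably finite case, the groupoid models of Li \cite{Li} are untwisted, and hence real, when $K_0$ is torsion-free. To our knowledge the question has remained open both for classifiable algebras and in general. See \cite{STW} for the surrounding circle of problems.

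Our guide is a theorem of Garcia and Tener \cite{GT} on a finite-dimensional version of \eqref{eq-Implication}. If an irreducible matrix satisfies $T=UT^tU^*$ with $U$ unitary, then applying the symmetry twice shows that $U\overline{U}$ commutes with $T$, and it follows that $U\overline{U}=\pm I$. Irreducibility leaves no freedom to alter the sign, and when it is negative $T$ is not unitarily equivalent to a symmetric matrix. We reproduce this mechanism inside the $K_1$-group of a simple $C^*$-algebra. The main task is to find a substitute for irreducibility.

\begin{Definition}
Let $A$ be a noncommutative $C^*$-algebra with $A\cong A^{\op}$. The \emph{period} of $A$ is the least order, possibly $\infty$, of an antiautomorphism of $A$.
\end{Definition}

Odd powers of antiautomorphisms are antiautomorphisms, so the period is one of $2,4,8,\ldots,\infty$. It equals $2$ precisely when $A$ has a real form.

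\begin{Theorem}\label{TheoremMain}
The following hold.
\begin{enumerate}\addtolength{\itemsep}{0.5\baselineskip}
\item[I.] Every classifiable $C^*$-algebra has a real form.
\item[II.] For each $p\in\{4,8,16,\ldots,\infty\}$ there is a unital, simple, separable AH algebra $A_p$ with a unique tracial state which is isomorphic to its opposite and has period $p$.
\end{enumerate}
Moreover, suppose that $\beta$ is an antiautomorphism of a $C^*$-algebra $B$ stably isomorphic to $A_p$, and that $\beta^q$ acts trivially on $K_*(B)$ for some even $q>0$. Then $p$ is finite and divides $q$.
\end{Theorem}

AH algebras are nuclear and satisfy the UCT, so $\JS$-stability is the only hypothesis of Part I which $A_p$ lacks. Throughout, $\K$ denotes the compact operators. We often replace an antiautomorphism $\beta$ by the conjugate-linear $*$-automorphism $a\mapsto\beta(a^*)$. Standard facts on vector bundles can be found in \cite{Husemoller}.

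\section{Some consequences of Theorem \ref{TheoremMain}}

We prove the theorem in Section \ref{SectionProof}, after assembling its ingredients. Two applications can be given at once. Buss and Sims \cite{BS} observed that a groupoid $C^*$-algebra must be isomorphic to its opposite. Among simple nuclear algebras this condition is not sufficient.

\begin{Corollary}
Although $A_p\cong A_p^{\op}$, no $C^*$-algebra stably isomorphic to $A_p$ has a real form. In particular, $A_p$ is not stably isomorphic to the full or reduced $C^*$-algebra of a locally compact Hausdorff groupoid with a Haar system.
\end{Corollary}

\begin{proof}
Take $q=2$ in Theorem \ref{TheoremMain}. Pointwise conjugation of functions is a conjugate-linear involutive automorphism of a groupoid $C^*$-algebra.
\end{proof}

For matrices, the obstruction vanishes on passing from $T$ to $T\oplus T^t$ \cite{GT}. Tensor products play this role here.

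\begin{Corollary}
The algebras $A_p\otimes\JS$ and $A_p\otimes A_p$ have real forms.
\end{Corollary}

\begin{proof}
The first is classifiable. For the second, choose a conjugate-linear automorphism $\alpha$ of $A_p$ and use the involution $a\otimes b\mapsto\alpha(b)\otimes\alpha^{-1}(a)$.
\end{proof}

\section{Ingredient I: matrices congruent to their transposes}\label{SectionMatrices}

Fix $p\in\{4,8,\ldots,\infty\}$. Put $\zeta=e^{2\pi i/p}$ if $p$ is finite, and $\zeta=1+\sqrt2$ otherwise. In each case $\zeta$ is an algebraic unit and $-\zeta^{-1}$ is one of its Galois conjugates. Let $g_0\in GL_r(\Z)$ be multiplication by $\zeta$ on $\Z[\zeta]^4\cong\Z^r$. Then $r$ is even, and $g_0$ is diagonalizable of order $p$. Its eigenvalues are the conjugates of $\zeta$, each with multiplicity four. They are permuted by $\mu\mapsto-\mu^{-1}$, and none equals $-1$.

\begin{Definition}
Let $\W=\{\omega\in\Lambda^2\Z^r: g_0\omega=-\omega\}$. A matrix $g\in GL_r(\Q)$ \emph{transposes} $\W$ if $g\omega=-\omega$ for all $\omega\in\W$.
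\end{Definition}

If $\omega$ is written as a skew-symmetric matrix $\Omega$, then this equation reads $g\Omega g^t=\Omega^t$, which explains the name.

\begin{Lemma}\label{LemmaScalar}
If $g$ transposes $\W$, then $g=f(g_0)$ for some $f\in\Q[x]$ satisfying $f(\zeta)f(-\zeta^{-1})=-1$.
\end{Lemma}

\begin{proof}
Let $V_\mu\subseteq\C^r$ be the eigenspaces of $g_0$. For $x\in V_\mu$ and $y\in V_{-1/\mu}$ we have $x\wedge y\in\W\otimes\C$, so
\begin{equation}\label{eq-Wedge}
gx\wedge gy=-x\wedge y.
\end{equation}
Given $x\ne0$ in $V_\mu$, choose $y,y'\in V_{-1/\mu}$ with $x,y,y'$ independent. By \eqref{eq-Wedge}, $g$ preserves the planes spanned by $x,y$ and by $x,y'$, and hence the line $\C x$. Thus $g$ acts on $V_\mu$ as a scalar $z_\mu$, and $z_\mu z_{-1/\mu}=-1$. It follows that $g$ is a complex linear combination of powers of $g_0$. Since both matrices are rational, the coefficients may be taken rational.
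\end{proof}

\begin{Proposition}\label{PropositionOrder}
If $g$ transposes $\W$ and has finite order, then $p$ is finite and $g$ has order $p$.
\end{Proposition}

\begin{proof}
The number $f(\zeta)$ is a root of unity in $\Q(\zeta)$. If $p=\infty$, then $f(\zeta)=f(-\zeta^{-1})=\pm1$, contrary to Lemma \ref{LemmaScalar}. If $p$ is finite, then $f(\zeta)=\zeta^j$ for some $j$. Hence $g=g_0^j$ and $-1=\zeta^j(-\zeta^{-1})^j$, so $j$ is odd.
\end{proof}

For $p=4$, Lemma \ref{LemmaScalar} says that every $g$ which transposes $\W$ satisfies $g^2=-I$. This is our counterpart of the equation $U\overline U=-I$ in \cite{GT}. A similar phenomenon is known for orientation-reversing diffeomorphisms \cite{Mullner}.

\section{Ingredient II: the algebras $A_p$}\label{SectionAlgebra}

We use Villadsen's second construction \cite{Villadsen}, twisting its point evaluations by the elements of $\W$. Let $X_0=\R^r/\Z^r$, identify $H^*(X_0;\Z)$ with $\Lambda\Z^r$, and let $\sigma_0$ be the group automorphism of $X_0$ which induces $g_0$ on $H^1$. For $\omega\in\W$, let $L(\omega)$ be a Hermitian line bundle with first Chern class $\omega$.

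\begin{Definition}
A \emph{lift} of a homeomorphism $\sigma$ to a Hermitian vector bundle is a conjugate-linear isometric bundle map $J$ covering $\sigma$. If $p$ is finite, we also require that $J^p=\id$.
\end{Definition}

\begin{Lemma}\label{LemmaLift}
For each $\omega\in\W$, the map $\sigma_0$ has a lift to $L(\omega)$.
\end{Lemma}

\begin{proof}
Since $\sigma_0^*L(\omega)\cong\overline{L(\omega)}$, there is a conjugate-linear isometric bundle map $J$ covering $\sigma_0$. Suppose that $p$ is finite. Then $J^p$ is multiplication by a unimodular function $f$, and $f\circ\sigma_0=\overline f$ because $J^p$ commutes with $J$. As $-1$ is not an eigenvalue of $g_0$, the class of $f$ in $H^1(X_0;\Z)$ is zero. Also $f(0)=1$, since an antiunitary operator on a line squares to the identity. Therefore $f=e^{i\theta}$ with $\theta$ continuous and $\theta(0)=0$. The function $\theta\circ\sigma_0+\theta$ has values in $2\pi\Z$, so it vanishes. Hence $e^{-i\theta/p}$ commutes with $J$, and $e^{-i\theta/p}J$ is a lift.
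\end{proof}

Fix a sequence $\omega_1,\omega_2,\ldots$ in which every element of $\W$, including $0$, occurs infinitely often. Let $E_0$ be the trivial bundle over $X_0$ of rank $N_0=r/2+5$. We define manifolds $X_m$, homeomorphisms $\sigma_m$ with dense periodic points, and bundles $E_m$ of rank $N_m$ by induction.

Given these at stage $m-1$, choose a finite $\sigma_{m-1}$-invariant set $S_m\subseteq X_{m-1}$ with $|S_m|\ge m$ whose projection to each of $X_0,\ldots,X_{m-1}$ is $1/m$-dense. Put
\begin{equation*}
k_m=|S_m|N_{m-1},\qquad X_m=X_{m-1}\times\C P^{k_m},\qquad \sigma_m(x,z)=(\sigma_{m-1}x,\overline z).
\end{equation*}
Suppressing pullbacks, let $L_m=L(\omega_m)\otimes\mathcal O(1)$, where $\mathcal O(1)$ is the hyperplane bundle of the new factor, and let
\begin{equation}\label{eq-Bundle}
E_m=E_{m-1}\oplus\Big(\bigoplus_{s\in S_m}(E_{m-1})_s\Big)\otimes L_m.
\end{equation}
Then $N_m=N_{m-1}+k_m$, so
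\begin{equation}\label{eq-Numerics}
\dim X_m+12=2N_m+2,\qquad k_m\ge \tfrac r2+5+k_1+\cdots+k_{m-1}.
\end{equation}
Let $C_m$ be the algebra of continuous sections of $\End E_m$. We define $A_p$ to be the limit of the unital embeddings
\begin{equation}\label{eq-Connecting}
C_{m-1}\to C_m,\qquad a\mapsto a\oplus\Big(\bigoplus_{s\in S_m}a(s)\Big)\otimes1_{L_m}.
\end{equation}

\begin{Proposition}\label{PropositionAlgebra}
The algebra $A_p$ is simple and has a unique tracial state $\tau$. It has an antiautomorphism, whose order divides $p$ if $p$ is finite.
\end{Proposition}

\begin{proof}
By the density of the sets $S_m$, a nonzero element of $C_k$ has nowhere vanishing, and hence full, image in $C_m$ for large $m$. Thus $A_p$ is simple. By \eqref{eq-Connecting}, the restrictions to $C_{m-1}$ of two tracial states of $C_m$ differ in norm by at most $2/(1+|S_m|)$. This gives uniqueness of the trace.

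The map $\sigma_0$ lifts to $E_0$, and conjugation on $\C P^{k_m}$ has an involutive lift to $\mathcal O(1)$. Together with Lemma \ref{LemmaLift}, this gives a lift $J_m'$ of $\sigma_m$ to $L_m$. A lift $J_{m-1}$ of $\sigma_{m-1}$ to $E_{m-1}$ acts on $\bigoplus_{s\in S_m}(E_{m-1})_s$ because $S_m$ is invariant. Hence $J_m=J_{m-1}\oplus(J_{m-1}\otimes J_m')$ is a lift of $\sigma_m$ to \eqref{eq-Bundle}. The antiautomorphisms $a\mapsto J_ma^*J_m^{-1}$ are compatible with \eqref{eq-Connecting} and pass to the limit.
\end{proof}

\section{Ingredient III: a Chern number which detects positivity}\label{SectionChern}

Write $A=A_p$. We study the order on $K_0(C(Y,A))$ for auxiliary spaces $Y$, an idea familiar from ordered $K$-theory with coefficients \cite{DL}. Villadsen used Euler classes as obstructions to positivity. The dimensions in \eqref{eq-Numerics} are chosen so that, for the classes we need, a single Chern number is the only obstruction.

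Let $V=H^1(X_0;\Q)=\Q^r$, and let $t_m$ be the hyperplane class of $\C P^{k_m}$. Put
\begin{equation*}
R=\bigcup_mH^*(X_m;\Q)=\Lambda V\otimes\Q[t_1,t_2,\ldots]/(t_1^{k_1+1},t_2^{k_2+1},\ldots).
\end{equation*}
Let $R^d$ be the part of degree $d$, and let $I=\bigoplus_{d>0}R^d$. Write $I_j$ for the sum of the $R^d$ with $d>0$ and $d\equiv j\pmod 2$. Let $D$ be the derivation of $R$ which acts on $R^d$ as $d/2$.

For a finite complex $Y$, the group $K_0(C(Y,A))$ is the limit of the groups $K^0(X_m\times Y)$ under the maps
\begin{equation}\label{eq-KMap}
x\mapsto x+|S_m|\,(x|_{\mathrm{pt}\times Y})\,[L_m].
\end{equation}
A class is \emph{positive} if it is the class of a projection, or equivalently if it is represented by a vector bundle at all large stages.

Suppose that $e\in K_0(A)$ and $\tau(e)=1$. For large $m$, the class $e$ is represented by classes $e_m\in K^0(X_m)$ of rank $N_m$ with $e_m=e_{m-1}+k_m[L_m]$. Their total Chern classes satisfy
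\begin{equation}\label{eq-Whitney}
c(e_m)=c(e_{m-1})(1+\omega_m+t_m)^{k_m}.
\end{equation}
The coefficient of $t_m^{k_m}$ in the last factor is $1$. We may therefore define a linear functional on $R$ by
\begin{equation*}
\lambda_e(h)=\int_{X_m}c(e_m)\,h\qquad(\text{$m$ large}).
\end{equation*}

\begin{Lemma}\label{LemmaFunctional}
The functional $\lambda_e$ has the following properties.
\begin{enumerate}\addtolength{\itemsep}{0.5\baselineskip}
\item[(i)] For each $h\in R$ and all large $m$, $\lambda_e(t_mh)=k_m\lambda_e((1+\omega_m)h)$.
\item[(ii)] If $w\in R$ is nonzero and has parity $j$, then $\lambda_e(wxy)\neq0$ for some $x\in I_j$ and $y\in I_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), read off the coefficient of $t_m^{k_m-1}$ in \eqref{eq-Whitney}. For (ii), note that $c(e_m)$ is even and invertible and that $\dim X_m$ is even. Poincar\'e duality gives $h\in R$ of parity $j$ with $\lambda_e(wh)\ne0$. By (i), multiplying $h$ by $t_m(1+\omega_m)^{-1}$ for a large $m$ preserves this property. Do so twice.
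\end{proof}

For $j\ge1$, let $\Pi_j\subseteq K_0(C(S^j,A))$ be the union of the groups $\widetilde K^0(X_m\wedge S^j)$. On these groups \eqref{eq-KMap} is simply the pullback. If $y_j$ is the orientation class of $S^j$, then the formula
\begin{equation*}
c(\xi)=1+\gamma_j(\xi)\times y_j
\end{equation*}
defines a map $\gamma_j:\Pi_j\to I_j$. Cup products vanish on a suspension, so Newton's identities give $c_k(\xi)=(-1)^{k-1}(k-1)!\operatorname{ch}_k(\xi)$. Hence $\gamma_j$ is additive and induces an isomorphism $\Pi_j\otimes\Q\cong I_j$. For the Bott class $b\in\widetilde K^0(S^2)$, the same formula yields
\begin{equation}\label{eq-Bott}
\gamma_{j+2}(\xi b)=-(D+\tfrac j2)\gamma_j(\xi).
\end{equation}

\begin{Proposition}\label{PropositionPositive}
Let $Y=S^{j_1}\times\cdots\times S^{j_k}$, where $k\ge2$, each $j_i\ge1$, and $j_1+\cdots+j_k=12$. Let $\pi_i$ be the coordinate projections, and let $\pi:Y\to S^{12}$ have degree one. If $\tau(e)=1$, $\xi_i\in\Pi_{j_i}$, and $\eta\in\Pi_{12}$, then
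\begin{equation*}
x=e+\pi_1^*\xi_1+\cdots+\pi_k^*\xi_k+\pi^*\eta\in K_0(C(Y,A))
\end{equation*}
is positive if and only if
\begin{equation}\label{eq-Criterion}
\lambda_e\big(\gamma_{12}(\eta)\big)\pm\lambda_e\big(\gamma_{j_1}(\xi_1)\cdots\gamma_{j_k}(\xi_k)\big)=0.
\end{equation}
The sign depends only on $j_1,\ldots,j_k$.
\end{Proposition}

\begin{proof}
For large $m$, the class $x$ is represented by $x_m=e_m+\sum\pi_i^*\xi_i+\pi^*\eta$. This is a class of rank $N_m$ on the closed, connected, oriented manifold $X_m\times Y$, which has dimension $2N_m+2$. By the Whitney formula, the left side of \eqref{eq-Criterion} equals $\int c_{N_m+1}(x_m)$. If $x$ is positive, then $x_m$ is the class of a bundle of rank $N_m$ for large $m$, and this number is zero.

Conversely, suppose that the number is zero. For dimension reasons, $x_m+1$ is the class of a bundle of rank $N_m+1$. Its real rank is the dimension of the base, and its Euler number is zero. It therefore has a nowhere vanishing section, whose orthogonal complement represents $x_m$.
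\end{proof}

\section{Antiautomorphisms of $A_p$ transpose $\W$}\label{SectionRigidity}

The following proposition is our substitute for irreducibility. We identify $K_1(A)\otimes\Q=\Pi_1\otimes\Q$ with $I_1$ by means of $\gamma_1$.

\begin{Proposition}\label{PropositionRigidity}
Let $\alpha$ be a conjugate-linear $*$-automorphism of $A\otimes\K$ with $\tau\circ\alpha_*=\tau$ on $K_0(A)$. Then the map induced by $\alpha$ on $I_1$ preserves $V$, and its restriction $g$ to $V$ transposes $\W$.
\end{Proposition}

Fix such an $\alpha$. Applied pointwise, it induces an automorphism $\alpha_*$ of each group $K_0(C(Y,A))$. These automorphisms preserve positivity in both directions and are natural in $Y$. They satisfy $\alpha_*(xz)=\alpha_*(x)\overline z$ for $z\in K^0(Y)$.

For odd $j$, the group $\Pi_j$ is the kernel of evaluation at a point of $S^j$. For even $j$, it is the product of $\ker\tau\subseteq K_0(A)$ with $\widetilde K^0(S^j)$. Thus $\alpha_*\Pi_j=\Pi_j$ in both cases, and we obtain linear bijections
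\begin{equation*}
T_j=\gamma_j\alpha_*\gamma_j^{-1}:I_j\to I_j.
\end{equation*}
Since $\overline b=-b$, equation \eqref{eq-Bott} gives
\begin{equation}\label{eq-TBott}
T_{j+2}(D+\tfrac j2)=-(D+\tfrac j2)T_j.
\end{equation}
Put $\lambda=\lambda_{[1]}$ and $\lambda'=\lambda_{\alpha_*[1]}$. We first recover the cup product.

\begin{Lemma}\label{LemmaProduct}
There is a nonzero $\kappa\in\Q$ such that
\begin{equation}\label{eq-Forms}
\lambda'\big(T_{j_1}(h_1)\cdots T_{j_k}(h_k)\big)=\kappa\lambda(h_1\cdots h_k)
\end{equation}
whenever $k\ge2$, $j_1+\cdots+j_k=12$, and $h_i\in I_{j_i}$. Moreover,
\begin{equation}\label{eq-Multiplicative}
T_{i+j}(xy)=T_i(x)T_j(y)\qquad(x\in I_i,\ y\in I_j,\ i+j<12).
\end{equation}
\end{Lemma}

\begin{proof}
By Proposition \ref{PropositionPositive}, equation \eqref{eq-Criterion} holds for $([1],\xi_i,\eta)$ if and only if it holds for $(\alpha_*[1],\alpha_*\xi_i,\alpha_*\eta)$. Taking all $\xi_i=0$ shows that $\lambda$ and $\lambda'T_{12}$ have the same kernel in $I_{12}$. Both are nonzero there by Lemma \ref{LemmaFunctional}, so $\lambda'T_{12}=\kappa\lambda$ with $\kappa\ne0$.

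Now let the $\xi_i$ be arbitrary. After replacing $\xi_1$ by a positive integer multiple, we can choose $\eta$ so that \eqref{eq-Criterion} holds with $e=[1]$. Comparing this equation with its counterpart for $\alpha_*[1]$ gives \eqref{eq-Forms} for $h_i=\gamma_{j_i}(\xi_i)$. The general case follows by multilinearity.

Finally, put $n=12-i-j$. For every $h\in I_n$, two applications of \eqref{eq-Forms} give
\begin{equation*}
\lambda'\big(T_i(x)T_j(y)T_n(h)\big)=\kappa\lambda(xyh)=\lambda'\big(T_{i+j}(xy)T_n(h)\big).
\end{equation*}
Since $T_n$ is onto, Lemma \ref{LemmaFunctional}(ii) yields \eqref{eq-Multiplicative}.
\end{proof}

Next we recover the grading, up to a twist. Elements of $I$ are nilpotent, so $1+\ell$ is invertible for every $\ell\in R^2$.

\begin{Lemma}\label{LemmaGrading}
There is an $\ell\in R^2$ with the following properties for $j=1,2$.
\begin{enumerate}\addtolength{\itemsep}{0.5\baselineskip}
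\item[(i)] $T_j=-(1+\ell)T_{j+2}$.
\item[(ii)] If $x\in R^d\subseteq I_j$, then $(1+\ell)^{(d+j)/2}\,T_j(x)\in R^d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $v_j=-T_jT_{j+2}^{-1}$. For $1\le i,j\le4$ we claim that
\begin{equation}\label{eq-Multiplier}
v_i(x)\,y=v_{i+j}(xy)=x\,v_j(y)\qquad(x\in I_i,\ y\in I_j).
\end{equation}
Indeed, write $x=T_{i+2}(x')$ and $y=T_j(y')$. By \eqref{eq-Multiplicative} we have $xy=T_{i+j+2}(x'y')$, and so $v_{i+j}(xy)=-T_i(x')T_j(y')=v_i(x)y$. The second equality is proved in the same way.

Taking $y=t_m$ with $m$ large shows that $v_1=v_3$ and $v_2=v_4$. Let $v$ be the resulting operator on $I$. Applying $v$ to \eqref{eq-TBott}, we find that
\begin{equation}\label{eq-Conjugate}
T_j(D+\tfrac j2)=v(D+\tfrac j2)T_j\qquad(1\le j\le4).
\end{equation}
For $j=1,2$, subtract \eqref{eq-TBott} from the instance $j+2$ of \eqref{eq-Conjugate} and use $T_j=-vT_{j+2}$. The result is
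\begin{equation*}
T_{j+2}=\big(v(D+\tfrac j2+1)-(D+\tfrac j2)v\big)T_{j+2}.
\end{equation*}
Hence $u=v-1$ satisfies $Du-uD=u$, which means that $u$ raises degrees by exactly two.

By \eqref{eq-Multiplier}, $u(t_1)t_m=t_1u(t_m)$. Choose $m>1$ so that $t_m$ does not occur in $u(t_1)$, and reduce modulo $t_1$. It follows that $u(t_1)=t_1\ell$ for some $\ell\in R^2$. If $x\in R^1$ or $x\in R^2$, then \eqref{eq-Multiplier} gives $(u(x)-\ell x)t_1=0$. Multiplication by $t_1$ is injective in degrees below $2k_1$, so $u(x)=\ell x$. These elements generate $I$, and $u(xy)=u(x)y$. Thus $v$ is multiplication by $1+\ell$, proving (i).

For (ii), put $s=(d+j)/2$ and $z=T_j(x)$. By \eqref{eq-Conjugate}, $(1+\ell)(D+\frac j2)z=sz$. Since $D\ell=\ell$, we obtain
\begin{equation*}
(D+\tfrac j2)\big((1+\ell)^sz\big)=s\ell(1+\ell)^{s-1}z+s(1+\ell)^{s-1}z=s(1+\ell)^sz.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropositionRigidity}]
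By Lemma \ref{LemmaGrading}(ii) there is a $g\in GL(V)$ with
\begin{equation}\label{eq-g}
T_1(x)=(1+\ell)^{-1}gx\qquad(x\in V).
\end{equation}
We must show that $\ell=0$ and that $g$ transposes $\W$. Define $\varphi=-(1+\ell)T_2$ on $I_2$. By \eqref{eq-Multiplicative} and Lemma \ref{LemmaGrading}(i),
\begin{equation}\label{eq-Module}
T_2(yx)=\varphi(y)T_2(x)\qquad(x,y\in I_2).
\end{equation}
In particular, $\varphi$ is an injective ring homomorphism. By \eqref{eq-Multiplicative} and \eqref{eq-g},
\begin{equation}\label{eq-PhiOmega}
\varphi(\omega)=-(1+\ell)^{-1}g\omega\qquad(\omega\in\Lambda^2V).
\end{equation}

We next compute $\varphi(t_m)$. For $y\in R^2$, call the largest $n$ with $y^n\ne0$ the \emph{height} of $y$. The element $(1+\ell)\varphi(t_m)$ lies in $R^2$ by Lemma \ref{LemmaGrading}(ii), and it has the same height $k_m$ as $t_m$. Write it as $\omega'+\sum_{i\in J}c_it_i$, with $\omega'\in\Lambda^2V$ and all $c_i\ne0$. Its height is then $\sum_{i\in J}k_i$ plus the height of $\omega'$, and the latter is at most $r/2$. The growth condition in \eqref{eq-Numerics} forces $J=\{m\}$ and $\omega'=0$. Thus
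\begin{equation}\label{eq-Phit}
\varphi(t_m)=a_m(1+\ell)^{-1}t_m\qquad\text{for some $a_m\in\Q$.}
\end{equation}

Let $x,h\in I_2$ and put $z=T_2(x)T_{10}(h)$. Every product of two elements of $I_2$ has this form. Equations \eqref{eq-Forms} and \eqref{eq-Module} give
\begin{equation*}
\lambda'(z)=\kappa\lambda(xh),\qquad \lambda'(\varphi(y)z)=\kappa\lambda(yxh)\quad(y\in I_2).
\end{equation*}
Fix $\omega\in\W$. For all large $m$ with $\omega_m=\omega$, Lemma \ref{LemmaFunctional}(i) now yields
\begin{equation*}
\lambda'(\varphi(t_m)z)=\kappa k_m\lambda\big((1+\omega)xh\big)=k_m\lambda'\big((1+\varphi(\omega))z\big).
\end{equation*}
Substitute \eqref{eq-PhiOmega} and \eqref{eq-Phit}, and apply Lemma \ref{LemmaFunctional}(i) to the left side. For each $z$, and all sufficiently large $m$ with $\omega_m=\omega$, we obtain
\begin{equation}\label{eq-Tail}
a_m\,\lambda'\Big(\frac{1+\omega}{1+\ell}\,z\Big)=\lambda'\Big(\frac{1+\ell-g\omega}{1+\ell}\,z\Big).
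\end{equation}
By Lemma \ref{LemmaFunctional}(ii), the coefficient of $a_m$ is nonzero for some $z$. Hence $a_m$ is eventually equal to a constant $a$ along the infinite set $\{m:\omega_m=\omega\}$. Then \eqref{eq-Tail} holds for every $z$ with $a$ in place of $a_m$, and the same lemma gives
\begin{equation*}
a(1+\omega)=1+\ell-g\omega.
\end{equation*}
Comparing degrees, $a=1$ and $\omega=\ell-g\omega$. The choice $\omega=0$ shows that $\ell=0$. Therefore $g\omega=-\omega$ for all $\omega\in\W$.
\end{proof}

\section{Real algebras attain every stably finite invariant}\label{SectionModels}

We turn to the material needed for Part I. The construction follows Elliott's theorem on the range of the invariant \cite{Elliott} (see also \cite{GLN,Li}), with two adjustments which make it work over $\R$. Torsion in $K_0$ is placed on $8$-cells, where the Bott class is real. The boundary conditions of each algebra are chosen after the homotopies leading into it, so that the disconnectedness of the orthogonal groups does no harm.

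In this section algebras, bundles, and representations are real, and homomorphisms are unital. Statements about $K$-theory, traces, simplicity, and irreducibility refer to the complexification.

\begin{Lemma}\label{LemmaMoore}
For each finite abelian group $\Theta$ and finitely generated abelian group $G$ there is a pointed, connected, finite complex $M(\Theta,G)$ with $\widetilde K^0=\Theta$ and $K^1=G$. These complexes have the following properties.
\begin{enumerate}\addtolength{\itemsep}{0.5\baselineskip}
\item[(i)] Any homomorphisms $\Theta\to\Theta'$ and $G\to G'$ are induced by a pointed map $M(\Theta',G')\to M(\Theta,G)$.
\item[(ii)] Every element of $\Theta$ is the reduced class of the complexification of a real bundle of rank $8$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Decompose both groups into cyclic summands. Take a wedge with one space $S^7\cup_ne^8$ for each summand $\Z/n$ of $\Theta$, and one space $S^2\cup_ne^3$ or $S^3$ for each summand $\Z/n$ or $\Z$ of $G$. The cellular cochain complexes of the two parts are free resolutions of $\Theta$ and $G$, and they also compute $K$-theory. A homomorphism lifts to these resolutions. The dual chain map is realized by a homotopy commutative square of wedges of spheres, and hence by a map of mapping cones. This proves (i).

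The group $\Theta$ is generated by pullbacks of the generator of $\widetilde K^0(S^8)$, and complexification $\widetilde{KO}{}^0(S^8)\to\widetilde K^0(S^8)$ is an isomorphism. On a complex of dimension at most $8$, every stable real class has a representative of rank $8$. This proves (ii).
\end{proof}

\begin{Definition}
Let $F=\bigoplus_{i=1}^kM_{u_i}(\R)$, and let $\xi$ be a bundle of rank $u_1$ over $M(\Theta,G)$. Replace the first summand of $F$ by the sections of $\End\xi$ to obtain an algebra $P$. Evaluation at the base point gives a surjection $\ev:P\to F$. For $1\le j\le l$, let $\mu_j,\mu_j':F\to M_{d_j}(\R)$ be representations such that the map $\delta:\Z^k\to\Z^l$ with coordinates $(\mu_j)_*-(\mu_j')_*$ is onto. The associated \emph{block} is
\begin{equation*}
B=\Big\{(a,f)\in P\oplus\bigoplus_jC([0,1],M_{d_j}(\R)): f_j(0)=\mu_j(\ev a),\ f_j(1)=\mu_j'(\ev a)\Big\}.
\end{equation*}
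We write $Q:B\to F$ for the surjection $(a,f)\mapsto\ev a$.
\end{Definition}

Since $\delta$ is onto, the six-term sequence for $B\to P$ gives
\begin{equation}\label{eq-BlockK}
K_0(B)=\ker\delta\oplus\Theta\subseteq\Z^k\oplus\Theta=K_0(P),\qquad K_1(B)=K_1(P)=G.
\end{equation}
For finite-dimensional representations of $B$, write $\pi\simeq\pi'$ if a continuous path of representations joins $\pi$ to an orthogonal conjugate of $\pi'$.

\begin{Lemma}\label{LemmaHomotopy}
Let $B$ be a block.
\begin{enumerate}\addtolength{\itemsep}{0.5\baselineskip}
\item[(i)] Each irreducible representation is the complexification of a real representation $\pi$, and $\pi\simeq\nu Q$ for some representation $\nu$ of $F$.
\item[(ii)] If $\nu,\nu'$ are representations of $F$ and $\nu_*=\nu'_*$ on $\ker\delta$, then $(\nu\oplus\nu'')Q\simeq(\nu'\oplus\nu'')Q$ for some representation $\nu''$ of $F$.
\end{enumerate}
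\end{Lemma}

\begin{proof}
The irreducible representations are the matrix summands of $P$ and the evaluations at points of $M(\Theta,G)$ or of the open intervals. Moving such a point to the base point or to an endpoint proves (i).

For (ii), surjectivity of $\delta$ gives $\nu_*-\nu'_*=\sum_j(c_j-c_j')((\mu_j)_*-(\mu_j')_*)$ with integers $c_j,c_j'\ge0$. Put $\nu''=\bigoplus_j(c_j'\mu_j\oplus c_j\mu_j')$. Then $\nu\oplus\nu''$ is orthogonally equivalent to $\nu'\oplus\bigoplus_j(c_j\mu_j\oplus c_j'\mu_j')$, and $\mu_jQ\simeq\mu_j'Q$ for each $j$.
\end{proof}

\begin{Proposition}\label{PropositionModels}
Let $G_0,G_1$ be countable abelian groups and let $\Delta$ be a nonempty metrizable Choquet simplex. Let $\rho:G_0\to\Aff\Delta$ be a homomorphism, and let $u\in G_0$ satisfy $\rho(u)=1$. Then there is a simple inductive limit of blocks whose $K$-groups, unit class, trace simplex, and pairing are $(G_0,G_1,u,\Delta,\rho)$.
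\end{Proposition}

\begin{proof}
Let $\Theta$ be the torsion subgroup of $G_0$, and let $H$ be a countable dense subgroup of $\Aff\Delta$. Give $\Gamma=(G_0/\Theta)\oplus H$ the strict order induced by $(x,h)\mapsto\rho(x)+h$. This is a noncyclic simple dimension group with order unit $(u,0)$ and state space $\Delta$ \cite[Ch.~14]{Goodearl}. By \cite{EHS}, it is the $K_0$-group of a simple, infinite-dimensional, unital AF algebra $F=\varinjlim(F_n,\iota_n)$ with trace simplex $\Delta$. We take each $F_n$ to be a sum of real matrix algebras. By passing to a subsequence as we proceed, we can make all multiplicities of $\iota_n$ as large as we wish.

Lift the canonical map $K_0(F_n)\to\Gamma$ to a homomorphism $s_n:K_0(F_n)\to G_0\oplus H$. Its $H$-component has free, finitely generated range. Choosing a basis of the range, we regard this component as a surjection $\delta_n:K_0(F_n)\to\Z^{l_n}$. Then $\delta_n[1]=0$, and $\delta_{n+1}(\iota_n)_*$ vanishes on $\ker\delta_n$.

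We construct blocks $B_n$ with data $F_n$, $\delta_n$, $M(\Theta_n,G_{1,n})$, $\xi_n$, $P_n$, $Q_n$, where the subgroups $\Theta_n$ and $G_{1,n}$ increase to $\Theta$ and $G_1$. We require that the map
\begin{equation*}
\chi_n:K_0(P_n)=K_0(F_n)\oplus\Theta_n\to G_0\oplus H,\qquad \chi_n(x,t)=s_n(x)+t,
\end{equation*}
send $[1]$ to $(u,0)$. For $n=1$, take the first summand of $F_1$ to have size at least $8$ and choose $\Theta_1$ to contain $(u,0)-s_1[1]$. Lemma \ref{LemmaMoore} supplies $\xi_1$ with this reduced class. Each coordinate of $\delta_1$ is a difference of two representations, and these have equal dimensions because $\delta_1[1]=0$. Given $B_n$, we obtain $B_{n+1}$ and $\phi_n:B_n\to B_{n+1}$ in three steps.
\medskip

\noindent\textsc{Step 1}: Fix a dense sequence in each block as it is constructed. Choose a finite sum $\pi$ of irreducible representations of $B_n$ such that $\|\pi(a)\|\ge\|a\|/2$ whenever $a$ is the image in $B_n$ of one of the first $n$ terms of the first $n$ sequences. By Lemma \ref{LemmaHomotopy}(i), $\pi\simeq\pi_0Q_n$ for some representation $\pi_0$ of $F_n$. Choose $F_{n+1}$ so that all multiplicities of $\iota_n$ exceed
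\begin{equation}\label{eq-Large}
9+2^{n+2}(\dim\pi+\operatorname{rank}\xi_n).
\end{equation}

\noindent\textsc{Step 2}: Let $e_i$ be the standard basis of $K_0(F_n)$. Choose $\Theta_{n+1}\supseteq\Theta_n$ to contain the torsion elements $s_n(e_i)-s_{n+1}((\iota_n)_*e_i)$, and choose $G_{1,n+1}\supseteq G_{1,n}$. Let $w$ be a pointed map which induces these inclusions. Let $m_i$ be the multiplicity of the $i$th summand of $F_n$ in the first summand of $F_{n+1}$. Choose bundles $\eta_i$ with reduced classes $s_n(e_i)-s_{n+1}((\iota_n)_*e_i)$, of rank $m_1-1$ for $i=1$ and $m_i$ otherwise. We take each to be the sum of a bundle of rank $8$ and a trivial bundle. With $u_i$ denoting the sizes of the summands of $F_n$, put
\begin{equation*}
\xi_{n+1}=w^*\xi_n\oplus\bigoplus_i\R^{u_i}\otimes\eta_i.
\end{equation*}
Define $\psi:P_n\to P_{n+1}$ to be $a\mapsto(a_1\circ w)\oplus\bigoplus_i(\ev a)_i\otimes1_{\eta_i}$ in the first summand, and $\iota_n\circ\ev$ in the others. Then $\chi_{n+1}\psi_*=\chi_n$, and $\psi$ induces the inclusion on $K_1$.

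By \eqref{eq-Large}, each component of the composite $B_n\to P_n\to P_{n+1}$ has a constant direct summand equivalent to $\pi_0Q_n$. Replace this summand by $\pi$, and call the new homomorphism $\theta:B_n\to P_{n+1}$. The induced maps on $K$-theory are unchanged.
\medskip

\noindent\textsc{Step 3}: Write the coordinates of $\delta_{n+1}$ as differences of representations $\mu_j,\mu_j'$ of $F_{n+1}$, and let $\nu$ be a faithful representation of $F_{n+1}$. For any representation $\mu$ of $F_{n+1}$ we have $\mu\circ\ev\circ\,\theta\simeq\mu\iota_nQ_n$. Every representation of $F_n$ is contained in a multiple of $\nu\iota_n$. Hence Lemma \ref{LemmaHomotopy}(ii) shows that, after adding the same multiple of $\nu$ to $\mu_j$ and $\mu_j'$, we have
\begin{equation*}
\mu_j\circ\ev\circ\,\theta\simeq\mu_j'\circ\ev\circ\,\theta.
\end{equation*}
Replace $\mu_j'$ by an orthogonal conjugate so that a path joins these two representations. Then add further copies of $\nu$ to $\mu_j$ and $\mu_j'$, extending the path by a constant, until the original path accounts for at most $2^{-n-2}$ of the dimension. The resulting $\mu_j,\mu_j'$ define $B_{n+1}$, and $\theta$ together with the paths defines $\phi_n$.
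\medskip

Let $B=\varinjlim(B_n,\phi_n)$. The maps $\chi_n$ identify $\varinjlim K_0(P_n)$ with $G_0\oplus H$, since they give isomorphisms onto the subgroup $\Theta$ and the quotient $\Gamma$. By \eqref{eq-BlockK}, $K_0(B_n)=\chi_n^{-1}(G_0)$. Thus $(K_0(B),K_1(B),[1])=(G_0,G_1,u)$.

Every irreducible representation of $B_{n+1}$, composed with $\phi_n$, contains the representation $\pi$ of Step 1. Hence each nonzero quotient map of $B$ decreases norms by at most a factor of two on a dense set. Thus $B$ is simple.

It remains to compute the traces. Take an irreducible representation of the $i$th summand of $P_{n+1}$ and compose it with $\theta$. The result agrees with the $i$th component of $\iota_nQ_n$ apart from direct summands of dimension at most $\dim\pi+\operatorname{rank}\xi_n$. By \eqref{eq-Large}, their normalized traces differ in norm by at most $2^{-n-1}$. Step 3 adds at most $2^{-n-1}$ for evaluations along the intervals. Taking closed convex hulls, we obtain
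\begin{align}
\|\tau Q_{n+1}\phi_n-\tau\iota_nQ_n\|&\le2^{-n}&&(\tau\in T(F_{n+1})),\label{eq-Trace1}\\
\operatorname{dist}\big(\tau\phi_n,\,T(F_n)\circ Q_n\big)&\le2^{-n}&&(\tau\in T(B_{n+1})).\label{eq-Trace2}
\end{align}
For $\tau\in T(F)$, the pullbacks to $B_n$ of the traces $\tau Q_m$ converge as $m\to\infty$, uniformly in $\tau$, by \eqref{eq-Trace1}. They define $\widehat\tau\in T(B)$ with $\|\widehat\tau|_{B_n}-\tau Q_n\|\le2^{1-n}$. The map $\tau\mapsto\widehat\tau$ is affine and continuous. It is injective because composition with the surjection $Q_n$ is isometric.

Given $\tau'\in T(B)$, use \eqref{eq-Trace2} to choose $\tau_n\in T(F_n)$ with $\|\tau'|_{B_n}-\tau_nQ_n\|\le2^{-n}$. Then $\|\tau_{n+1}\iota_n-\tau_n\|\le3\cdot2^{-n}$ by \eqref{eq-Trace1}. Hence the $\tau_n$ converge to some $\tau\in T(F)$, and $\|(\widehat\tau-\tau')|_{B_n}\|\to0$. Therefore $\widehat\tau=\tau'$, and $T(B)\cong\Delta$. Finally, $Q_{n+1}\phi_n$ and $\iota_nQ_n$ agree on $K_0$. For $x\in K_0(B_n)$ it follows that $\widehat\tau(x)=\tau((Q_n)_*x)=\rho(\chi_nx)(\tau)$.
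\end{proof}

\section{Proof of Theorem \ref{TheoremMain}}\label{SectionProof}

\subsection{Classifiable algebras}
Let $A$ be classifiable. If $A$ has no tracial state, then it is purely infinite \cite{Rordam}, and every Kirchberg algebra satisfying the UCT has a real form \cite{Boersema}.

Otherwise, apply Proposition \ref{PropositionModels} to the invariant
\begin{equation}\label{eq-Invariant}
\big(K_0(A),\,K_1(A),\,[1],\,T(A),\,\rho_A\big),
\end{equation}
where $\rho_A$ is the pairing of $K_0(A)$ with traces. The complexification $B$ of the resulting algebra is unital, simple, and separable. It is a limit of type I algebras, so it is nuclear and satisfies the UCT. Thus $B\otimes\JS$ is classifiable and has the invariant \eqref{eq-Invariant}. The classification theorem states that classifiable algebras with isomorphic invariants \eqref{eq-Invariant} are isomorphic (see \cite{CGSTW} for this formulation and its history). Hence $A\cong B\otimes\JS$. The algebra $\JS$ is the $C^*$-algebra of an \'etale groupoid \cite{DPS}, so it has a real form. Since $B$ has one too, so does $A$. This proves Part I.

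\subsection{The obstruction}
Let $B$, $\beta$, and $q$ be as in the final assertion of the theorem. Tensoring $a\mapsto\beta(a^*)$ with entrywise conjugation on $\K$ gives a conjugate-linear automorphism $\alpha$ of $B\otimes\K\cong A_p\otimes\K$. Since $q$ is even, $\alpha^q=\beta^q\otimes\id$, which acts trivially on $K$-theory.

By Proposition \ref{PropositionAlgebra}, $A_p\otimes\K$ has only one densely defined lower semicontinuous trace up to scaling. Thus $\tau\circ\alpha_*=c\tau$ for some $c>0$, and $c^q=1$ forces $c=1$. Proposition \ref{PropositionRigidity} now shows that $\alpha$ acts on $V\subseteq K_1(A_p)\otimes\Q$ by a matrix $g$ which transposes $\W$. As $g^q=I$, Proposition \ref{PropositionOrder} implies that $p$ is finite and divides $q$.

\subsection{The period of $A_p$}
By Proposition \ref{PropositionAlgebra}, $A_p$ is a unital, simple, separable AH algebra with a unique tracial state. It has an antiautomorphism, of order dividing $p$ when $p$ is finite. An antiautomorphism of finite order has even order, because $A_p$ is noncommutative. By the preceding subsection, none exists if $p=\infty$, and otherwise its order is a multiple of $p$. Hence $A_p$ has period $p$, which proves Part II. \qed

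\begin{thebibliography}{99}

\bibitem{Boersema} J.~L. Boersema, \emph{The range of united $K$-theory}, J. Funct. Anal. \textbf{235} (2006).

\bibitem{BS} A. Buss and A. Sims, \emph{Opposite algebras of groupoid $C^*$-algebras}, Israel J. Math. \textbf{244} (2021).

\bibitem{CGSTW} J.~R. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis, and S. White, \emph{Classifying $*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{Connes} A. Connes, \emph{A factor not anti-isomorphic to itself}, Ann. of Math. \textbf{101} (1975).

\bibitem{DHP} M. Dadarlat, I. Hirshberg, and N.~C. Phillips, \emph{Simple nuclear $C^*$-algebras not equivariantly isomorphic to their opposites}, arXiv:1602.04612.

\bibitem{DL} M. Dadarlat and T.~A. Loring, \emph{Classifying $C^*$-algebras via ordered, mod-$p$ $K$-theory}, Math. Ann. \textbf{305} (1996).

\bibitem{DPS} R.~J. Deeley, I.~F. Putnam, and K.~R. Strung, \emph{Constructing minimal homeomorphisms on point-like spaces and a dynamical presentation of the Jiang--Su algebra}, J. Reine Angew. Math. \textbf{742} (2018).

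\bibitem{EHS} E.~G. Effros, D.~E. Handelman, and C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. \textbf{102} (1980).

\bibitem{Elliott} G.~A. Elliott, \emph{An invariant for simple $C^*$-algebras}, Canadian Mathematical Society 1945--1995, Vol.~3, 1996.

\bibitem{FH} I. Farah and I. Hirshberg, \emph{A simple AF algebra not isomorphic to its opposite}, arXiv:1612.01170.

\bibitem{GT} S.~R. Garcia and J.~E. Tener, \emph{Unitary equivalence of a matrix to its transpose}, J. Operator Theory \textbf{68} (2012).

\bibitem{Giordano} T. Giordano, \emph{Antiautomorphismes involutifs des facteurs de von Neumann injectifs I}, J. Operator Theory \textbf{10} (1983).

\bibitem{GLN} G. Gong, H. Lin, and Z. Niu, \emph{A classification of finite simple amenable $\JS$-stable $C^*$-algebras I}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{42} (2020).

\bibitem{Goodearl} K.~R. Goodearl, \emph{Partially ordered abelian groups with interpolation}, Amer. Math. Soc., 1986.

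\bibitem{HP} I. Hirshberg and N.~C. Phillips, \emph{Simple nuclear $C^*$-algebras with an internal asymmetry}, Anal. PDE \textbf{16} (2023).

\bibitem{Husemoller} D. Husemoller, \emph{Fibre bundles}, third ed., Springer, 1994.

\bibitem{Jones} V.~F.~R. Jones, \emph{A $\mathrm{II}_1$ factor anti-isomorphic to itself but without involutory antiautomorphisms}, Math. Scand. \textbf{46} (1980).

\bibitem{Li} X. Li, \emph{Every classifiable simple $C^*$-algebra has a Cartan subalgebra}, Invent. Math. \textbf{219} (2020).

\bibitem{Mullner} D. M\"ullner, \emph{Orientation reversal of manifolds}, Algebr. Geom. Topol. \textbf{9} (2009).

\bibitem{Phillips} N.~C. Phillips, \emph{A simple separable $C^*$-algebra not isomorphic to its opposite algebra}, Proc. Amer. Math. Soc. \textbf{132} (2004).

\bibitem{PV} N.~C. Phillips and M.~G. Viola, \emph{A simple separable exact $C^*$-algebra not anti-isomorphic to itself}, Math. Ann. \textbf{355} (2013).

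\bibitem{Rordam} M. R{\o}rdam, \emph{The stable and the real rank of $\JS$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem{STW} C. Schafhauser, A. Tikuisis, and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{Villadsen} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999).

\end{thebibliography}

\end{document}
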